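\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\MC}{MAXCUT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\ket}[1]{\lvert#1\rangle}

\title{Estimating MAX-CUT:\\Tight Quantum Query, Communication, and Time Bounds}
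\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The MAX-CUT value of an $n$-vertex graph can be estimated within $\eps n^2$ from the subgraph induced by $O(1/\eps^2)$ random vertices. This takes $O(1/\eps^4)$ adjacency queries and $2^{O(1/\eps^2)}$ time. He \cite{He26} showed that the query bound is optimal for non-adaptive classical algorithms, and that adaptive ones need $\Omega(1/\eps^3)$ queries.

We prove that even \emph{quantum} algorithms need $\Omega(1/\eps^4)$ queries. We also determine the two-party communication complexity of approximating the value within a factor $1\pm\eps$. For all small $\eps$ and all $n\ge1/\eps^2$ it is
\[
\Theta\bigl(n\log(2\eps^2n)/\eps^2\bigr),
\]
and the lower bound allows any number of rounds, quantum messages and prior entanglement. This determines the one-pass streaming space of the problem up to a constant factor, and shows that $p$ passes save at most a factor $O(p)$. Finally, under randomized Gap-ETH, additive error $\eps n^2$ requires time $2^{\Omega(1/\eps^2)}$.

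Our hard instances hide a seed on which the two halves of the graph have matching hash values. We prove that the hash is a quantum-proof extractor, and a cut-and-paste argument then shows that the match cannot be detected. The match nevertheless raises the MAX-CUT value. The reason is that graphs with $O(n)$ vertices and $O(nd)$ edges can simulate any bounded-degree constraint system on $n$ variables with a gap of order $n\sqrt d$.
\end{abstract}

\section{Introduction}\label{sec:intro}

How much of a graph must be examined to learn the size of its maximum cut? Goldreich, Goldwasser and Ron \cite{GGR98} discovered that an estimate within $\eps n^2$ needs only $\mathrm{poly}(1/\eps)$ entries of the adjacency matrix. After a sequence of improvements \cite{AFKK03,RV07,MS08,GMRS22}, three recent papers, by He \cite{He26}, Bender and Krauthgamer \cite{BK26}, and Bei and Wu \cite{BW26}, showed that it is enough to solve the problem on $O(1/\eps^2)$ random vertices. For relative error $\eps$ in graphs of any density, a folklore algorithm solves the problem on $O(n/\eps^2)$ random edges.

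Both algorithms collect the entire sample and then try all of its cuts, although the output is a single number. One might hope to do better. The extreme eigenvalues of a matrix, for example, can be approximated by a quantum algorithm that reads few of its entries, or by two players who exchange only a few vectors. We show that MAX-CUT admits no such savings. Table~\ref{tab} summarizes the results.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Resource & Error & Earlier lower bound & This work\\
\midrule
Quantum queries & $\eps n^2$ & $\Omega(1/\eps^3)$, classical only \cite{He26} & $\Theta(1/\eps^4)$\\
One-pass space & $1\pm\eps$ & $\Omega(n)$ \cite{KK19,KP22} & $\Theta(n\log(2\eps^2n)/\eps^2)$\\
Passes $\times$ space & $1\pm\eps$ & $\Omega(n^{1/3})$ \cite{FMW25} & $\Theta(n\log(2\eps^2n)/\eps^2)$\\
Two-party communication & $1\pm\eps$ & question raised in \cite{KK15} & $\Theta(n\log(2\eps^2n)/\eps^2)$\\
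Time, under Gap-ETH & $\eps n^2$ & $2^{\Omega(1/\eps)}$, folklore & $2^{\Theta(1/\eps^2)}$\\
\bottomrule
\end{tabular}
\caption{Estimating the MAX-CUT value for small $\eps$ and $n\ge1/\eps^2$. The upper bounds in the last column were known. The earlier streaming bounds hold for every approximation ratio above $1/2$, while ours require small $\eps$.}
\label{tab}
\end{table}

Our first result rules out a quantum speedup in the adjacency matrix model.

\begin{theorem}[Informal statement for Theorem~\ref{thm:query}]
For small $\eps$ and $n\ge1/\eps^2$, a quantum algorithm needs $\Omega(1/\eps^4)$ queries to estimate the MAX-CUT value within $\eps n^2$.
\end{theorem}

The quartic bound was proved for non-adaptive classical algorithms in \cite{He26,BW26}. Quantum algorithms include adaptive randomized ones, so the theorem also covers the case left open in \cite{He26}. It applies to MAX-2CSP as well, where it matches the upper bound of that paper.

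The query bound comes from an argument about communication. Kogan and Krauthgamer \cite[Section~4]{KK15} asked for the complexity of approximating MAX-CUT when the edges are divided between two players who may interact for many rounds. We answer this for every sufficiently small error, up to an absolute constant factor.

\begin{theorem}[Informal statement for Theorem~\ref{thm:comm}]
For small $\eps$ and $n\ge1/\eps^2$, the randomized and the quantum communication complexity of approximating the MAX-CUT value within a factor $1\pm\eps$ are both $\Theta(n\log(2\eps^2n)/\eps^2)$. A $p$-pass streaming algorithm needs space $\Omega(n\log(2\eps^2n)/(p\eps^2))$.
\end{theorem}

Bounds of this order were known for tasks from which much of the input can be reconstructed. Sketches that preserve \emph{all} cuts are treated in \cite{ACK16,CKST19}. The closest work is that of Liu, Nguyen, Singer and Woodruff \cite{LNSW26}. They prove an $\Omega(n\log(\eps^2n)/\eps^2)$ bound for one-pass algorithms that output a \emph{cut}. For constant $\eps$, they prove a bound of the same order for \emph{deterministic} one-pass algorithms that output the value. For randomized estimation of the value, Kapralov and Krachun \cite{KK19} proved a one-pass bound of $\Omega(n)$, and Kallaugher and Parekh \cite{KP22} proved a quantum version. The multi-pass bound of Fei, Minzer and Wang \cite{FMW25} uses instances that become easy with about $\sqrt n$ space \cite{Sin25}.

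Our reduction also explains the running time $2^{O(1/\eps^2)}$ of the known approximation schemes \cite{MS08,Yar14,He26}.

\begin{theorem}[Informal statement for Theorem~\ref{thm:time}]
Under randomized Gap-ETH, the MAX-CUT value cannot be estimated within $\eps n^2$ in time $2^{o(1/\eps^2)}\mathrm{poly}(n)$.
\end{theorem}

The Gap-ETH hardness of sparse instances (see \cite[Section~7.2]{JKR19}) gives only $2^{\Omega(1/\eps)}$, by taking $\eps=\Theta(1/n)$.\footnote{The preprint \cite{GMRS21} announced running time $2^{O(\eps^{-1}\log\log(1/\eps))}$. By our theorem such an algorithm would refute Gap-ETH. The later paper \cite{GMRS22} of the same authors concerns tolerant bipartiteness testing with a gap of more than a factor two, which is consistent with our result.}

\paragraph{Organization.}
After an overview (Section~\ref{sec:overview}) and preliminaries (Section~\ref{sec:prelim}), we prove the simulation theorem and the time bound in Section~\ref{sec:sim}. We construct the hard distributions in Section~\ref{sec:hard} and show that they are indistinguishable in Section~\ref{sec:ind}. The query and communication bounds follow in Section~\ref{sec:final}.

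\section{Proof overview}\label{sec:overview}

Let $d=\Theta(1/\eps^2)$. We want two distributions on graphs with $O(N)$ vertices and $O(Nd)$ edges whose MAX-CUT values differ by $\Omega(N\sqrt d)$. Distinguishing them should cost $\Omega(Nd\log(N/d))$ qubits, a constant fraction of the description of the graph. The query bound uses the case $N=\Theta(d)$.

\subsection{Hiding a match}

\paragraph{Earlier approaches.}
The lower bounds of \cite{He26} plant a slightly biased partition in a random graph. This creates an outlying eigenvalue, which two players can find cheaply by power iteration. The arguments of \cite{CKST19,LNSW26} identify the graph by asking many questions of one sketch, and they do not apply to a randomized interactive protocol that answers one question. The positive-weight quantum adversary method cannot exceed $O(1/\eps)$, because yes and no inputs differ in an $\Omega(\eps)$ fraction of their entries (see \cite{MdW16}).

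\paragraph{Our approach.}
Alice and Bob hold independent random matrices $A$ and $A'$. Each has $N$ columns, $O(N)$ rows, and $d$ entries $\pm1$ in every row. A Gaussian seed $x\in\R^N$ assigns to each row $a$ the bit $\sgn\sin(K\ip ax/\sqrt d)$, where $K$ is a large constant. We add noise to these bits and reduce the result modulo a linear code. This gives a hash value for each matrix. In a yes instance, the two hash values match, up to a public shift, on a seed that neither player knows.

The seed has only $O(N)$ relevant bits. However, the row bits for $m=\Theta(d\log(N/d))$ independent seeds have nearly full joint entropy. By taking the $2m$-th moment of a suitable operator, we deduce that a small constant times $Nm$ qubits of information about $A$ reveal almost nothing about its hash value on a random seed. The error is $2^{-\Omega(N)}$. In other words, the hash is a quantum-proof extractor; see \cite{RK05,DV10} for this notion. Passing from one seed to many is related to the multi-instance method for quantum advice \cite{CGLQ20,Liu23}.

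Thus, on independent inputs, neither player ever learns anything about the other's hash value. The quantum cut-and-paste argument of Jain, Radhakrishnan and Sen \cite{JRS03} then shows that they cannot notice a match. That argument loses a factor equal to the number of rounds, which is harmless with an exponentially small error.

The usual simulation of queries by communication \cite{BCW98} would lose a factor $\log N$. We avoid the loss by working with a measure of information, which we call leakage, that can be bounded directly in both models.

\subsection{Detecting a match with a cut}

A cut should guess $x$, guess the numbers $u=\ip ax/\sqrt d$, and check the match. The term $2yu-y^2$ rewards a correct guess $y=u$. After scaling by $\sqrt d$, its bilinear part consists of $O(d)$ edges of constant weight. The remaining terms form a constraint system of bounded degree, but their weights are of order $\sqrt d$. Making $\sqrt d$ copies of each constraint would use too many vertices.

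We instead simulate $d$ heavy constraints together. Up to a constant, their total value is a squared norm $\norm v^2$, where $v\in\R^d$ is linear in the variables. An average of $|\ip gv|$ over $O(d)$ random sign vectors $g$ approximates a multiple of $\norm v$, and one new vertex computes each absolute value. This is the classical embedding of $\ell_2$ into $\ell_1$ \cite{FLM77}. Such embeddings were used for the hardness of matrix norms in \cite{BGGLT19}. Appending a long vector of fixed length to $v$ makes the norm almost affine in $\norm v^2$. The cost is $O(d)$ vertices for $d$ constraints, which is what all three tight bounds require.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary and $\ln$ for the natural logarithm. The symbol $\norm\cdot$ is the Euclidean or operator norm, $\norm\cdot_F$ is the Frobenius norm, $\norm\cdot_1$ is the trace norm, and $\preceq$ is the semidefinite order. Sign vectors are multiplied coordinatewise.

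\paragraph{MAX-CUT.}
For nonnegative edge weights $p_{uv}$,
\[
\MC=\max_{s\in\{\pm1\}^n}\frac12\sum_{u<v}p_{uv}(1-s_us_v).
\]
Input graphs are simple and unweighted. The \emph{$L$-fold blow-up} replaces each vertex by $L$ mutually nonadjacent copies. It multiplies $\MC$ by exactly $L^2$, because the value of a cut is affine in the fraction of copies of any one vertex placed on a given side.

\paragraph{Queries and protocols.}
A quantum query maps $\ket{\{u,v\},b}$ to $\ket{\{u,v\},b\oplus G_{uv}}$. In the communication problem, Alice and Bob hold disjoint edge sets whose union is $G$. Estimates must be correct with probability at least $2/3$ on every input.

In a \emph{protocol}, each player has an input register, and the players share an arbitrary finite-dimensional pure state independent of the inputs. They take turns applying a unitary, controlled on their own input, and handing over a message register. Input registers are used only as controls and are never sent. We assume that Alice sends the first and last messages. Bob produces the output by a measurement controlled on his input. Private and public randomness can be included in the shared state.

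\begin{definition}[Leakage]
A protocol has \emph{leakage at most $\ell$} if the following holds for each message. Start the receiver's input register, together with a reference register that the receiver keeps, in any pure state. Let $\rho_A$ be the state of all the receiver's registers just after the message arrives, when the sender has classical input $A$. Then there is a density matrix $\omega$ with $\rho_A\preceq2^\ell\omega$ for all $A$.
\end{definition}

Applying fixed functions to the inputs before running a protocol does not increase leakage, since the receiver's original input can be moved to the reference register. The next lemma uses standard arguments. Its second part is the dimension count of \cite{FGGS99}, based on the polynomial method \cite{BBCMW01}.

\begin{lemma}\label{lem:leak}
\begin{enumerate}[label=(\roman*)]
\item A protocol that sends $q$ qubits in total has leakage at most $2q$.
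\item Divide the pairs of $[n]$ between the players, and give each player the corresponding entries of $G$. A $q$-query quantum algorithm is simulated by a protocol with $2q+1$ messages and leakage at most $\log\sum_{j\le q}\binom{n^2}{j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Follow the state of one player as a function of the other's input $A$. Initially it is independent of $A$. The player's own operations, including sending qubits, are channels independent of $A$, and they preserve $\preceq$. The other player's local operations do not affect this state. When a qubit $Q$ joins the player's registers $R$, summing over the four Pauli matrices on $Q$ gives
\[
\rho_{RQ}\preceq\sum_PP\rho_{RQ}P=4\,\rho_R\otimes(I/2).
\]
So each received qubit costs a factor of at most four.

(ii) The players pass the entire workspace back and forth. Alice applies the algorithm's unitaries and her part of each query, and Bob applies his part. For a classical input of the sender, the receiver's state is pure. It is a vector-valued polynomial of degree at most $q$ in the sender's edge indicators. It therefore lies in a fixed subspace of dimension at most $\sum_{j\le q}\binom{n^2}j$. Take $\omega$ to be maximally mixed on that subspace.
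\end{proof}

Uhlmann's theorem and the Fuchs--van de Graaf inequality give the following.

\begin{proposition}[{see \cite[Chapter~3]{Wat18}}]\label{prop:uhl}
If the reduced states of unit vectors $\psi,\phi$ on a register differ by $\Delta$ in trace norm, then some unitary $U$ on the remaining registers satisfies $\norm{U\psi-\phi}\le\sqrt\Delta$.
\end{proposition}

\paragraph{Concentration and moment bounds.}
We use the inequalities of Hoeffding and Bernstein, including the following forms.

\begin{proposition}[{\cite[Chapter~2]{Ver18}}]\label{prop:conc}
Let $X_1,\dots,X_H$ be independent with subgaussian norm at most $b$, and let $0<\tau\le1$. Each of the following events has probability at most $2e^{-c\tau^2H}$, where $c>0$ is absolute: the average of the $|X_i|$ differs from its mean by more than $\tau b$; the average of the $X_i^2$ differs from its mean by more than $\tau b^2$.
\end{proposition}

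For a uniform sign vector $g$ and a fixed real vector $V\ne0$, the $L^1$ Berry--Esseen theorem \cite{CGS11}, applied to the function $|\cdot|$, gives
\begin{equation}\label{eq:be}
\Bigl|\E|\ip gV|-\sqrt{2/\pi}\,\norm V\Bigr|
=O\Bigl(\sum_j|V_j|^3/\norm V^2\Bigr)=O(\norm V_\infty).
\end{equation}

\section{Simulating local constraints by cuts}\label{sec:sim}

Let $D$ be a positive integer and let $n\ge d$. We consider objectives
\begin{equation}\label{eq:obj}
\Phi(s)=\sum_jf_j(s)-\frac1{\sqrt d}\sum_{u<v}b_{uv}s_us_v,\qquad s\in\{\pm1\}^n.
\end{equation}
The family $(f_j)$ is \emph{$D$-local} if each $f_j$ is a function of between $1$ and $D$ variables, each variable occurs in at most $D$ terms, and $|f_j|\le D$. The array $b$ is \emph{admissible} if
\[
-Dd/n\le b_{uv}\le D\quad\text{for all }u<v,\qquad \sum_{u<v}b_{uv}=0.
\]

\begin{theorem}[Simulation]\label{thm:sim}
For every $D$ and $\zeta>0$ there are $C,\lambda,d_0>0$ with the following property. For $n\ge d\ge d_0$ and every $D$-local family $(f_j)$, there are a number $\mu$ and a randomized map $b\mapsto G_b$ into simple graphs on a fixed set of at most $Cn$ vertices such that:
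\begin{enumerate}[label=(\alph*)]
\item For each admissible $b$, with probability at least $0.99$, the graph $G_b$ has at most $Cnd$ edges and
\[
\bigl|\MC(G_b)-\mu-\lambda\sqrt d\,\max\Phi\bigr|\le\zeta\lambda n\sqrt d.
\]
\item Each pair of vertices is associated in advance with at most one entry of $b$. Once the coins are fixed, whether the pair is an edge depends only on that entry.
\item If $d=n$, $b=0$ and the $f_j$ are Boolean, then $G_0$ and $\mu$ can be generated in randomized polynomial time, with (a) holding with probability at least $0.98$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
We transform the objective in four steps. All additive constants that arise are independent of $b$.

\emph{Step 1: making the objective quadratic.}
Pad the family with zero terms on no variables until it has exactly $Dn$ terms. Introduce a variable $o_j$ for each term, replace $f_j(s)$ by $f_j(o_js)$, and add
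\begin{equation}\label{eq:ref}
\frac1n\Bigl(\sum_jo_j\Bigr)^2-D^2n.
\end{equation}
The new objective is invariant under negating all variables. We may therefore assume that the fraction $p$ of indices with $o_j=-1$ is at most $1/2$. Compared with setting every $o_j=1$, the local terms gain at most $2pD^2n$, while \eqref{eq:ref} loses $4p(1-p)D^2n\ge2pD^2n$. So the maximum is unchanged.

Suppose $f_j$ has variable set $S$. Then $f_j(o_js)+D$ is a nonnegative combination of the indicators of $o_js_S=z$, for $z\in\{\pm1\}^S$. Each indicator satisfies
\[
\mathbf 1[o_js_S=z]=\max_{t\in\{\pm1\}}\tfrac12(o_j+t)\bigl(\ip z{s_S}-(|S|-1)o_j\bigr).
\]
Indeed, $t=-o_j$ gives $0$, while $t=o_j$ gives $1$ if $o_js_S=z$ and at most $-1$ otherwise. Use a new variable $t$ for each indicator, and write $s$ for the enlarged list of variables. The local terms become a constant plus
\[
\sum_{e=\{u,v\}}h_es_us_v.
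\]
This sum is over a graph with $O_D(n)$ edges and maximum degree $O_D(1)$, and $|h_e|=O_D(1)$.

\emph{Step 2: reducing the coefficients to $O(1/\sqrt d)$.}
Divide these edges into $O_D(n/d)$ groups of at most $d$ edges. For one group, define a vector $\mathbf v$, linear in $s$, by
\[
\mathbf v_e=\sqrt{|h_e|/2}\,\bigl(s_u+\sgn(h_e)s_v\bigr).
\]
Then $\norm{\mathbf v}^2=\sum_e|h_e|+\sum_eh_es_us_v$, and $\norm{\mathbf v}_\infty\le D_1$ for some $D_1=O_D(1)$. So it suffices to simulate $\norm{\mathbf v}^2$.

Let $\Lambda\ge D_1$ and $\Lambda'$ be large integer constants. Introduce new variables $t\in\{\pm1\}^d$ and put $V=(\mathbf v,\Lambda t)$. Then
\[
\norm V^2=\Lambda^2d+\norm{\mathbf v}^2\le2\Lambda^2d,\qquad \norm V_\infty\le\Lambda.
\]
The vector $V$ takes at most $2^{3d}$ values. Choose $H=\Lambda'd$ independent uniform sign vectors $g_i$. By \eqref{eq:be}, Proposition~\ref{prop:conc} and a union bound, with probability at least $1-2^{-d}$ all these values satisfy
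\begin{equation}\label{eq:embed}
\frac1H\sum_{i=1}^H|\ip{g_i}V|=\sqrt{2/\pi}\,\norm V+O\bigl(\Lambda+\Lambda\sqrt{d/\Lambda'}\bigr),
\end{equation}
with an absolute implied constant. Fix such vectors. With new variables $y_1,\dots,y_H$, replace $\norm{\mathbf v}^2$ by
\begin{equation}\label{eq:gadget}
\frac{\sqrt{2\pi}\,\Lambda\sqrt d}{H}\sum_{i=1}^Hy_i\ip{g_i}V-2\Lambda^2d.
\end{equation}
Maximizing over $y$ produces the absolute values in \eqref{eq:embed}. Since $|\sqrt{1+a}-1-a/2|\le a^2/8$ for $a\ge0$,
\[
\bigl|2\Lambda\sqrt d\,\norm V-2\Lambda^2d-\norm{\mathbf v}^2\bigr|\le D_1^4d/(4\Lambda^2).
\]
Thus, for all $s$ and $t$, the maximum of \eqref{eq:gadget} over $y$ differs from $\norm{\mathbf v}^2$ by
\[
d\cdot O\bigl(D_1^4/\Lambda^2+\Lambda^2/\sqrt{\Lambda'}+\Lambda^2/\sqrt d\bigr).
\]
Choose $\Lambda$, then $\Lambda'$, then $d_0$, so that the errors of all groups sum to at most $\zeta n/2$. From now on, implied constants depend on $D$ and $\zeta$. The quadratic coefficients in \eqref{eq:gadget} are $O(1/\sqrt d)$. Each group involves $O(d)$ variables, and each variable is involved in $O(1)$ groups.

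\emph{Step 3: making the weights nonnegative.}
The objective is now a constant minus $d^{-1/2}\sum b'_{uv}s_us_v$. The array $b'$ is a sum of pieces. Each piece is supported on the pairs of a set $U$ and has entries at least $-\nu_U$:
\begin{itemize}
\item $b$ and \eqref{eq:ref} together give one piece, with $|U|=O(n)$ and $\nu_U=(D+2)d/n$;
\item each group gives one piece, with $|U|=O(d)$ and $\nu_U=O(1)$.
\end{itemize}
For each piece, enlarge $U$ to a set $U^+$ by adding $|U|$ new variables, and subtract
\[
\frac{\nu_U}{2\sqrt d}\Bigl(\sum_{u\in U^+}s_u\Bigr)^2.
\]
The new variables can always make this square zero, so the maximum is unchanged. The effect on $b'$ is to add $\nu_U$ on every pair in $U^+$.

There are now $O(n)$ variables. All entries of $b'$ lie in $[0,C']$ for a constant $C'$. Their sum is $O(nd)$, and it is independent of $b$ because $\sum b_{uv}=0$. The weighted graph with $p_{uv}=b'_{uv}/C'$ therefore has MAX-CUT value
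\[
\mu'+\frac{\sqrt d}{2C'}\bigl(\max\Phi\pm\zeta n/2\bigr),
\]
where $\mu'$ is independent of $b$.

\emph{Step 4: removing the weights.}
Take the $L$-fold blow-up and keep each pair independently with probability equal to its weight. This is $G_b$. Set $\mu=L^2\mu'$ and $\lambda=L^2/(2C')$. There are $2^{O(Ln)}$ cuts. Each cut size, and also the edge count, has variance $O(L^2nd)$. By Bernstein's inequality, with probability at least $0.99$ all of them are within $O(L^{3/2}n\sqrt d)$ of their means. For a large constant $L$ this is at most $\zeta\lambda n\sqrt d/2$, which proves (a).

To sample, compare the weight of each pair with an independent uniform number in $[0,1]$. The entry $b_{uv}$ affects only the weights between copies of $u$ and copies of $v$, which proves (b).

If $d=n$, there are $O(1)$ groups, so randomly chosen $g_i$ satisfy \eqref{eq:embed} in all groups with probability $1-O(2^{-n})$. All other steps are explicit, and inverse-polynomial precision suffices for the real numbers involved. This proves (c).
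\end{proof}

\subsection{The running time lower bound}

We use the randomized Gap Exponential Time Hypothesis \cite{Din16,MR17} in the following form. There are $c_0,\delta_0>0$ and $D\ge3$ such that no randomized $O(2^{c_0n})$-time algorithm solves this problem: given a 3-CNF formula on $n$ variables, each occurring in at most $D$ clauses, decide whether it is satisfiable or every assignment violates at least $\delta_0n$ clauses. The usual form, with $O(n)$ clauses, implies this one by the degree reduction of \cite{PY91}.

\begin{theorem}[Time lower bound]\label{thm:time}
Under randomized Gap-ETH there is $c>0$ such that no randomized algorithm, given $\eps$ and a graph $G$, estimates $\MC(G)$ within $\eps|V(G)|^2$ in time $2^{c/\eps^2}\mathrm{poly}(|V(G)|)$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:sim}(c) to the clause indicators, with $\zeta=\delta_0/4$. The resulting graph has at most $Cn$ vertices. With probability at least $0.98$, its MAX-CUT value lies on the correct side of a known threshold, with margin at least $\lambda\delta_0n^{3/2}/4$. An estimate with $\eps=\lambda\delta_0/(5C^2\sqrt n)$ therefore decides the problem with probability at least $0.65$, and repetition amplifies this. Since $1/\eps^2=O(n)$, a sufficiently small $c$ contradicts the hypothesis.
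\end{proof}

\section{Hard distributions}\label{sec:hard}

We first need a code of low rate that is locally computable and has no short parity checks. The construction is the standard one from random sparse equations, as in \cite{BOT02}.

\begin{lemma}\label{lem:code}
There is an absolute constant $\delta\in(0,1)$ such that, for all large $M$, there is a map $c:\{\pm1\}^{M_0}\to\{\pm1\}^M$ with $M_0\le10^{-5}M$ and the following properties. Each $c_i$ is a product of three inputs, and each input occurs $O(1)$ times. For every $I\subseteq[M]$ with $1\le|I|\le\delta M$, the product $\prod_{i\in I}c_i$ is not constant.
\end{lemma}
\begin{proof}
Let $M'=\lfloor10^{-5}M/2\rfloor$. For each $i$, draw three independent uniform elements of $[M']$. Suppose that no element is drawn exactly once by a given set of $j\le\delta M$ indices. Then at least $3j/2$ of their $3j$ draws repeat an earlier one. The probability that this happens for some nonempty set is at most
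\[
\sum_{1\le j\le\delta M}\Bigl(\frac{eM}j\Bigr)^j2^{3j}\Bigl(\frac{3j}{M'}\Bigr)^{3j/2}\le\sum_{j\ge1}\bigl(O(\sqrt\delta)\bigr)^j<1
\]
for small $\delta$. Fix draws for which it does not happen. Split each element into as few copies as possible so that every copy is used at most $6\cdot10^5$ times. This adds at most $10^{-5}M/2$ elements. Take one input for each copy. Every product in the statement still contains an input exactly once.
\end{proof}

\paragraph{Parameters.}
Fix the absolute constants
\[
\beta=\frac\delta2,\quad\theta=\frac\beta4,\quad\gamma=\frac{\theta^2}{128},\quad K=\frac8\beta,\quad\kappa=\frac1{50K^2},\quad\eta=\frac\kappa{200},\quad W_0=2^{512}.
\]
Two more integer constants, first $J$ and then $r$, are chosen in Lemma~\ref{lem:gap}. Finally, $d_0$ is large in terms of all these constants. For integers $d\ge d_0$ and $W\ge W_0$, put
\[
N=dW,\qquad k=\lfloor\gamma N\rfloor,\qquad M=rk.
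\]
The notation $o(1)$ refers to $N\to\infty$, uniformly in $d$ and $W$.

Divide $[N]$ into $d$ \emph{windows} of size $W$. A \emph{random row} $a\in\{0,\pm1\}^N$ has one nonzero entry in each window, with independent uniform positions and signs. Thus $\norm a^2=d$ and $\E[aa^T]=I/W$. For a matrix with $k$ rows, let $\deg(j)$ count the nonzero entries in column $j$. Call the matrix \emph{spread} if
\[
\sum_j\deg(j)^2\le4k^2d^2/N.
\]
A similar degree condition appears in \cite{LNSW26}.

\begin{lemma}\label{lem:spread}
A matrix of $k$ independent random rows is spread with probability at least $1-1/N$.
\end{lemma}
\begin{proof}
Let $Y=k^2d^2/N$. For large $d_0$ we have $N\le kd\le Y$. Let $X$ count the choices of two rows and a window in which they use the same position. Then $\sum_j\deg(j)^2=kd+2X$. The indicators counted by $X$ are pairwise independent, so the mean and variance of $X$ are at most $\binom k2d/W\le Y/2$. If the matrix is not spread, then $X>3Y/2$. By Chebyshev's inequality this has probability at most $1/(2Y)$.
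\end{proof}

A \emph{random block} consists of $k$ independent random rows, conditioned on being spread. A \emph{random input} is the $M\times N$ matrix formed by stacking $r$ independent random blocks. For a matrix $A$ with rows $a_i$ and a seed $x\in\R^N$, define
\[
Z_x(A)_i=\sgn\sin\bigl(K\ip{a_i}x/\sqrt d\bigr).
\]
Seeds are always standard Gaussian. We ignore the null set of seeds for which one of these sines can vanish.

\begin{definition}[Hard distributions]
Both distributions produce a triple $(A,A',\sigma)$, where $A$ and $A'$ are independent random inputs and $\sigma\in\{\pm1\}^M$. Under $\cD_0$, the vector $\sigma$ is uniform and independent of $A,A'$. Under $\cD_1$,
\[
\sigma=Z_x(A)\cdot e\cdot Z_x(A')\cdot e'\cdot c(w).
\]
Here $x$ is a seed, $w$ is uniform in $\{\pm1\}^{M_0}$, and the entries of $e,e'$ are signs of mean $1/2$. All these choices are independent. Alice receives $A$, Bob receives $A'$, and $\sigma$ is public.
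\end{definition}

\paragraph{The objective.}
Admissible arrays cannot have large negative entries, so we encode signs by positions. For a row $a$, let $\bar a\in\R^{2N}$ be the concatenation of the indicator vectors of $\{j:a_j=1\}$ and $\{j:a_j=-1\}$, with $1/(2W)$ subtracted from every coordinate. Its entries sum to zero. For $\xi\in\R^{2N}$, put
\[
u_i(\xi)=\ip{\bar a_i}\xi/\sqrt d,\qquad u'_i(\xi)=\ip{\bar a'_i}\xi/\sqrt d.
\]
If $\xi=(x,-x)$, then $u_i(\xi)=\ip{a_i}x/\sqrt d$.

Let $\cG=\{(s_1+\dots+s_J)/\sqrt J:s\in\{\pm1\}^J\}$. For $\xi\in\cG^{2N}$, $y,y'\in\cG^M$ and $w\in\{\pm1\}^{M_0}$, define
\begin{equation}\label{eq:phi}
\Phi=\sum_{i=1}^M\Bigl[2y_iu_i(\xi)-y_i^2+2y'_iu'_i(\xi)-y_i'^2+\kappa\sigma_ic_i(w)\sin(Ky_i)\sin(Ky'_i)\Bigr]-\frac MN\norm\xi^2.
\end{equation}

\begin{lemma}\label{lem:gap}
For suitable constants $J,r,d_0$,
\[
\Pr_{\cD_0}\bigl(\max\Phi\le0.025\,\kappa M\bigr)\ge0.98,\qquad
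\Pr_{\cD_1}\bigl(\max\Phi\ge0.045\,\kappa M\bigr)\ge0.98.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:spread}, treating all rows as independent changes probabilities by at most $2r/N=o(1)$. We do so throughout the proof. Put
\[
\Xi(\xi)=\norm{u(\xi)}^2+\norm{u'(\xi)}^2-\frac MN\norm\xi^2.
\]
Completing the squares gives
\begin{equation}\label{eq:squares}
\Phi=\Xi(\xi)-\norm{y-u(\xi)}^2-\norm{y'-u'(\xi)}^2+\kappa\sum_i\sigma_ic_i(w)\sin(Ky_i)\sin(Ky'_i).
\end{equation}
Fix $\xi\in\cG^{2N}$. Each $u_i(\xi)$ is a sum of $d$ independent centered terms, one per window, of magnitude at most $2\sqrt{J/d}$. Hence its subgaussian norm is $O(\sqrt J)$. Its variance is at most $\norm\xi^2/(2N)$, with equality when $\xi$ has the form $(x,-x)$. Thus $\E\,\Xi(\xi)\le0$, with equality in that case. Proposition~\ref{prop:conc} gives
\begin{equation}\label{eq:xi}
\Pr\bigl(|\Xi(\xi)-\E\,\Xi(\xi)|>\eta M\bigr)\le2e^{-\Omega(\eta^2M/J^2)}.
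\end{equation}

\emph{The yes distribution.}
Let $\hat t$ be a nearest point of $\cG$ to $t\in\R$. The grid has spacing $2/\sqrt J$ and endpoints $\pm\sqrt J$, so $(t-\hat t)^2\le(1+t^4)/J$. For a standard Gaussian $t$, the mean squared error is therefore at most $4/J$.

Put $g_i=\ip{a_i}x/\sqrt d$ and $g'_i=\ip{a'_i}x/\sqrt d$. Each is a standard Gaussian. Evaluate $\Phi$ at $\xi=(\hat x,-\hat x)$, $y=\hat g$, $y'=\hat g'$ and the planted $w$. By \eqref{eq:squares} and the definition of $\sigma$,
\begin{equation}\label{eq:yes}
\Phi\ge\Xi(\xi)-\mathcal L+\kappa\sum_ie_ie'_i\,|\sin(Kg_i)|\,|\sin(Kg'_i)|,
\end{equation}
where
\[
\mathcal L=\norm{y-u(\xi)}^2+\norm{y'-u'(\xi)}^2+\kappa K\sum_i\bigl(|y_i-g_i|+|y'_i-g'_i|\bigr).
\]
We have $\E(y_i-g_i)^2\le4/J$ and $\E(u_i(\xi)-g_i)^2=\E\norm{\hat x-x}^2/N\le4/J$. Hence
\[
\E\mathcal L\le\bigl(32/J+4\kappa K/\sqrt J\bigr)M.
\]
Choose $J$ to make this at most $\eta M/100$. Then $\mathcal L\le\eta M$ with probability at least $0.99$. Since $x$ is independent of the rows, \eqref{eq:xi} gives $\Xi(\xi)\ge-\eta M$ with probability $1-o(1)$.

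Let $i\ne j$. Given the rows, $(g_i,g'_i,g_j,g'_j)$ is a centered Gaussian vector with unit variances. Each covariance is the inner product of two independent rows divided by $d$, so it has mean zero and variance $1/N$. The vector therefore converges in distribution to four independent standard Gaussians. Consequently the summands in \eqref{eq:yes} have pairwise covariances $o(1)$, and their mean tends to
\[
\tfrac14\bigl(\E|\sin(Kg_1)|\bigr)^2\ge\tfrac14\bigl(\E\sin^2(Kg_1)\bigr)^2=\tfrac1{16}\bigl(1-\exp(-2K^2)\bigr)^2>0.06.
\]
By Chebyshev's inequality, their sum is at least $0.055M$ with probability $1-o(1)$. Altogether, $\Phi\ge(0.055\kappa-2\eta)M=0.045\kappa M$ with probability at least $0.99-o(1)$.

\emph{The no distribution.}
For fixed $A,A',\xi,w$, Hoeffding's inequality gives
\[
\Pr_\sigma\Bigl(\sum_i\sigma_ic_i(w)\sin(Ku_i(\xi))\sin(Ku'_i(\xi))>M/100\Bigr)\le\exp(-M/20000).
\]
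There are $(J+1)^{2N}$ choices of $\xi$ and at most $2^{10^{-5}M}$ choices of $w$. Since $M\ge r\gamma N/2$, we can choose $r$ so large that union bounds apply both here and in \eqref{eq:xi}. With probability $1-o(1)$, for all $\xi$ and $w$, the displayed sum is at most $M/100$ and $\Xi(\xi)\le\eta M$.

Replacing $(u_i,u'_i)$ by $(y_i,y'_i)$ changes the product of sines by at most $K|y_i-u_i|+K|y'_i-u'_i|$. Since $\kappa Kt-t^2\le\kappa^2K^2/4$ for all $t$, equation \eqref{eq:squares} gives
\[
\max\Phi\le\bigl(\eta+\kappa/100+\kappa^2K^2/2\bigr)M=0.025\,\kappa M.\qedhere
\]
\end{proof}

\begin{lemma}[Hard graphs]\label{lem:graphs}
There are an absolute constant $c_1>0$, an absolute integer constant $C_1$, thresholds $\tau_\sigma$, and a public-coin map from $(A,A',\sigma)$ to graphs $G$ on $C_1N$ vertices with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Given $\sigma$ and the coins, the vertex pairs split into two fixed classes. The edges in the first are determined by $A$, and those in the second by $A'$.
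\item Under $\cD_0$, with probability at least $0.96$, we have $|E(G)|\le C_1Nd$ and $\MC(G)\le\tau_\sigma-c_1N\sqrt d$.
\item Under $\cD_1$, with probability at least $0.96$, we have $|E(G)|\le C_1Nd$ and $\MC(G)\ge\tau_\sigma+c_1N\sqrt d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write each coordinate of $\xi$ as a sum of $J$ signs divided by $\sqrt J$. Write each coordinate of $y,y'$ as the negative of such an expression. Then \eqref{eq:phi} has the form \eqref{eq:obj} on $n_1=\Theta(N)$ variables, with $n_1\ge N\ge d$.

The terms $2y_iu_i$ and $2y'_iu'_i$ give the array $b$. Its nonzero entries are coordinates of $2\bar a_i/J$ or $2\bar a'_i/J$. They lie in $[-d/N,2]$ and sum to zero. The remaining terms depend on the input only through $\sigma$. For a large constant $D$, these terms are $D$-local by Lemma~\ref{lem:code}, and $b$ is admissible.

Apply Theorem~\ref{thm:sim} with a constant $\zeta$ for which $\zeta n_1\le0.005\kappa M$, and pad with isolated vertices. Set $\tau_\sigma=\mu+0.035\lambda\kappa M\sqrt d$. Part (b) of that theorem gives (i). Part (a) and Lemma~\ref{lem:gap} give (ii) and (iii), with margin $0.005\lambda\kappa M\sqrt d=\Omega(N\sqrt d)$.
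\end{proof}

\section{Indistinguishability under bounded leakage}\label{sec:ind}

Set
\[
m=\lfloor\theta d\log W/1024\rfloor.
\]
For large $d_0$ we have $m\ge2$ and $km=\Theta(Nd\log W)$.

\begin{theorem}\label{thm:ind}
Suppose that, for each $\sigma$, the players run a protocol on $(A,A')$ with at most $T$ messages and leakage at most $\beta km/2$. Then their acceptance probabilities under $\cD_0$ and $\cD_1$ differ by at most $6T\,2^{-\beta k/8}$.
\end{theorem}

\subsection{The joint entropy of many hashes}

We first show that a random row is very unlikely to correlate with a fixed subspace, apart from the contribution of the diagonal.

\begin{lemma}\label{lem:proj}
Let $\Pi$ be an orthogonal projection on $\R^N$ and let $a$ be a random row. Then
\[
\Pr\Bigl(a^T\Pi a-\sum_j\Pi_{jj}a_j^2\ge d/4\Bigr)\le W^{-d/512}.
\]
\end{lemma}
\begin{proof}
Let $a^{(t)}$ be the part of $a$ in window $t$, and let $a^I=\sum_{t\in I}a^{(t)}$. The quantity in the statement is
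\[
Y=\sum_{t\ne t'}\ip{\Pi a^{(t)}}{a^{(t')}}=4\,\E_I\ip{\Pi a^I}{a^{[d]\setminus I}},
\]
where $I$ is a uniform subset of $[d]$. Put $L=\ln W$ and $\lambda=L/8$. Fix $I$ and $a^I$, and let $v=\Pi a^I$. If $s_t$ is the norm of $v$ on window $t$, then $\sum_ts_t^2\le d$.

The power series of $\cosh$ shows that $\sum_j(\cosh(\lambda v_j)-1)\le\cosh(\lambda s_t)-1$, where $j$ runs over window $t$. So, for $t\notin I$,
\[
\E\,e^{\lambda\ip v{a^{(t)}}}=\frac1W\sum_j\cosh(\lambda v_j)\le1+e^{\lambda s_t-L}\le2e^{\lambda^2s_t^2/(4L)}.
\]
Multiply over $t\notin I$, and use Jensen's inequality for the average over $I$. This gives $\E\,e^{\lambda Y/4}\le2^de^{Ld/256}$. By Markov's inequality,
\[
\Pr(Y\ge d/4)\le2^de^{Ld/256-Ld/128}=(2W^{-1/256})^d\le W^{-d/512}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $X=(x_1,\dots,x_m)$ consist of independent seeds. Let $\mu_X$ be the distribution of $(Z_{x_1}(A),\dots,Z_{x_m}(A))$ over a random input $A$. With probability at least $1-2\cdot2^{-\beta km}$ over $X$,
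\begin{equation}\label{eq:good}
2^{Mm}\sum_z\mu_X(z)^2\le2^{2\beta Mm}.
\end{equation}
\end{lemma}
\begin{proof}
Take independent random blocks $F$ and $F'$. Let $a_1,\dots,a_k$ be the rows of $F'$. Let $\Pi_i$ project onto the span of the rows of $F$ together with $a_1,\dots,a_{i-1}$. Call row $i$ \emph{exceptional} if the event of Lemma~\ref{lem:proj} holds for $\Pi_i$ and $a_i$.

Before we condition on $F'$ being spread, each row is exceptional with probability at most $W^{-d/512}$, given all earlier rows. The conditioning multiplies probabilities by at most two. So the probability that at least $\theta k$ rows are exceptional is at most
\begin{equation}\label{eq:bad}
2\cdot2^kW^{-\theta kd/512}\le2^{k+1-2km}\le2^{-km}.
\end{equation}

Next we bound the diagonal contributions. The projection $\Pi=\Pi_{k+1}$ has rank at most $2k$, and $\Pi_i\preceq\Pi$. In particular, $\sum_j\Pi_{jj}^2\le2k$. Since $F'$ is spread, Cauchy--Schwarz gives
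\[
\sum_i\sum_j(\Pi_i)_{jj}a_{ij}^2\le\sum_j\Pi_{jj}\deg(j)\le\sqrt{2k}\cdot\frac{2kd}{\sqrt N}\le\frac{\theta kd}4.
\]
Thus at most $\theta k$ rows have diagonal contribution at least $d/4$. Outside the event in \eqref{eq:bad}, at least $(1-2\theta)k$ rows satisfy $\norm{(I-\Pi_i)a_i}^2\ge d/2$. Call these rows \emph{fresh}.

Fix such $F,F'$ and draw a seed $x$. Reveal $Fx$, and then reveal the numbers $\ip{a_i}x$ in order. For a fresh row, the conditional distribution of $\ip{a_i}x/\sqrt d$ is Gaussian with variance at least $1/2$. Its density $\varphi$ satisfies $\int|\varphi'|\le2/\sqrt\pi$. The function $\sgn\sin(Kt)$ has an antiderivative bounded by $\pi/(2K)$. Integration by parts bounds its conditional mean by $2/K$ in absolute value. Hence the bit of a fresh row agrees with the corresponding bit of $Z_x(F)$ with conditional probability at most $1/2+1/K$. It follows that
\[
\Pr_x\bigl(Z_x(F)=Z_x(F')\bigr)\le2^{-(1-2\theta)k}(1+2/K)^k\le2^{-(1-\beta)k}.
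\]

Let $p_X$ be the probability, over $F,F'$, that the two blocks have the same bits on all $m$ seeds. By independence of the seeds and \eqref{eq:bad},
\[
\E_X\,p_X\le2^{-km}+2^{-(1-\beta)km}\le2\cdot2^{-(1-\beta)km}.
\]
By Markov's inequality, $2^{km}p_X\le2^{2\beta km}$ except with probability $2\cdot2^{-\beta km}$. The $r$ blocks of an input are independent, so the left side of \eqref{eq:good} equals $(2^{km}p_X)^r$.
\end{proof}

\subsection{Extraction against quantum information}

The image $\cC$ of the map $c$ is a subgroup of $\{\pm1\}^M$. Let $\Gamma=\{\pm1\}^M/\cC$, and write $[z]$ for the coset of $z$. The players' \emph{hash values} are
\[
S=[Z_x(A)\cdot e],\qquad S'=[Z_x(A')\cdot e'].
\]
Negating one row preserves the distribution of an input and flips one bit of $Z_x$. Hence, for every fixed seed, $S$ and $S'$ are independent and exactly uniform on $\Gamma$.

\begin{lemma}\label{lem:ext}
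Let $\rho_A$ and $\omega$ be density matrices with $\rho_A\preceq2^\ell\omega$ for all inputs $A$, where $\ell\le\beta km/2$. Put $\bar\rho=\E\rho_A$ and $\rho_{x,s}=\E[\rho_A\mid x,\,S=s]$. For a random seed $x$ and uniform $s\in\Gamma$,
\[
\E_{x,s}\norm{\rho_{x,s}-\bar\rho}_1\le4\cdot2^{-\beta k/4}.
\]
\end{lemma}
\begin{proof}
Let $P_{x,s}=\sgn(\rho_{x,s}-\bar\rho)$, a Hermitian matrix of norm at most one. Define
\[
Q_x(z)=\tfrac12\bigl(\E_eP_{x,[ze]}-\E_sP_{x,s}\bigr),\qquad H_A=\E_xQ_x(Z_x(A)).
\]
These matrices are also Hermitian of norm at most one, and
\begin{equation}\label{eq:dual}
\E_{x,s}\norm{\rho_{x,s}-\bar\rho}_1=2\,\E_A\tr(\rho_AH_A).
\end{equation}

Fix $x$, and let $\hat P(T)$, for $T\subseteq[M]$, be the Fourier coefficients of $z\mapsto P_{x,[z]}$. They are Hermitian. This function is invariant under $\cC$, so Lemma~\ref{lem:code} gives $\hat P(T)=0$ when $1\le|T|\le\delta M$. Averaging over $e$ multiplies $\hat P(T)$ by $2^{-|T|}$, and subtracting $\E_sP_{x,s}$ removes the constant coefficient. For uniform $z$, Parseval's identity gives
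\begin{equation}\label{eq:parseval}
\E_zQ_x(z)^2\preceq4^{-\delta M}\sum_T\hat P(T)^2=4^{-\delta M}\,\E_zP_{x,[z]}^2\preceq4^{-\delta M}I.
\end{equation}

For $X=(x_1,\dots,x_m)$ and $z=(z_1,\dots,z_m)$, put
\[
F_X(z)=\norm{Q_{x_m}(z_m)\cdots Q_{x_1}(z_1)\,\omega^{1/2}}_F^2\in[0,1].
\]
Applying \eqref{eq:parseval} to $z_m$, then to $z_{m-1}$, and so on, shows that the uniform mean of $F_X$ is at most $4^{-\delta Mm}$. If $X$ satisfies \eqref{eq:good}, then Cauchy--Schwarz and $F_X^2\le F_X$ give
\[
\E_{z\sim\mu_X}F_X(z)\le2^{\beta Mm}\,2^{-\delta Mm}\le2^{-\beta km}.
\]
For each $A$, the matrix $H_A^m$ is the expectation over $X$ of $Q_{x_m}(Z_{x_m}(A))\cdots Q_{x_1}(Z_{x_1}(A))$. Convexity of the squared Frobenius norm and Lemma~\ref{lem:entropy} now yield
\[
\E_A\tr(\omega H_A^{2m})=\E_A\norm{H_A^m\omega^{1/2}}_F^2\le\E_X\E_{z\sim\mu_X}F_X(z)\le3\cdot2^{-\beta km}.
\]
Finally, use Jensen's inequality, followed by $\rho_A\preceq2^\ell\omega$ and $H_A^{2m}\succeq0$:
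\[
\bigl(\E_A\tr(\rho_AH_A)\bigr)^{2m}\le\E_A\tr(\rho_AH_A^{2m})\le3\cdot2^{\ell-\beta km}\le3\cdot2^{-\beta km/2}.
\]
Taking the $2m$-th root and using \eqref{eq:dual} proves the lemma.
\end{proof}

\subsection{From extraction to interactive protocols}

The next lemma is the cut-and-paste argument of \cite{JRS03}; a distributional version appears in \cite{ATYY17}. We include the proof in the form we need.

Start Alice's input and reference registers in one of two pure states $\alpha_0,\alpha_1$, and Bob's in one of $\alpha'_0,\alpha'_1$. Let $\psi_t^{ij}$ be the global state after message $t$ in the run started from $\alpha_i\otimes\alpha'_j$. For odd $t$, let $\Delta_t$ be the trace-norm distance between Bob's states in $\psi_t^{00}$ and $\psi_t^{10}$. For even $t$, let it be the distance between Alice's states in $\psi_t^{00}$ and $\psi_t^{01}$.

\begin{lemma}\label{lem:paste}
The acceptance probabilities in runs $01$ and $11$ differ by at most $2\sum_{t\ge1}\sqrt{\Delta_t}$.
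\end{lemma}
\begin{proof}
By Proposition~\ref{prop:uhl}, there is a unitary $U_t$, on the registers kept by the sender of message $t$, that maps $\psi_t^{00}$ to within $\sqrt{\Delta_t}$ of $\psi_t^{10}$ for odd $t$, and of $\psi_t^{01}$ for even $t$. Let $U_0$ be a unitary taking $\alpha'_0$ to $\alpha'_1$, and put $\Delta_0=0$. Define
\[
E_t=\norm{U_t\psi_t^{01}-\psi_t^{11}}\quad(t\text{ odd}),\qquad E_t=\norm{U_t\psi_t^{10}-\psi_t^{11}}\quad(t\text{ even}).
\]
Then $E_0=0$.

Let $t$ be odd. The unitary $U_{t-1}$ acts on registers that Bob holds throughout step $t$. It commutes with Alice's operation in that step, and with $U_t$. Consecutive vectors in the sequence
\[
U_t\psi_t^{01},\qquad U_tU_{t-1}\psi_t^{00}=U_{t-1}U_t\psi_t^{00},\qquad U_{t-1}\psi_t^{10},\qquad\psi_t^{11}
\]
are therefore at distances at most $\sqrt{\Delta_{t-1}}$, $\sqrt{\Delta_t}$ and $E_{t-1}$, respectively. So $E_t\le E_{t-1}+\sqrt{\Delta_{t-1}}+\sqrt{\Delta_t}$, and the same holds for even $t$ by symmetry.

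At the last message this gives $E_t\le2\sum_{t'}\sqrt{\Delta_{t'}}$. That message is Alice's, so the last $U_t$ does not affect Bob's measurement. Acceptance probabilities on two unit vectors differ by at most their Euclidean distance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Under $\cD_1$, the vector $\sigma$ is uniform in the coset $SS'$. Since $S,S'$ are independent and uniform for each seed, $\sigma$ is uniform and independent of $x$. Given $(x,\sigma)$, the remaining variables can be sampled as follows. Choose $s\in\Gamma$ uniformly. Then independently draw $(A,e)$ conditioned on $S=s$, and $(A',e')$ conditioned on $S'=s[\sigma]$. Using two independent uniform hash values instead gives $\cD_0$.

Fix $\sigma$. Draw a seed $x$ and independent uniform $s_0,s_1,s'_0\in\Gamma$, and put $s'_1=s_1[\sigma]$. Apply Lemma~\ref{lem:paste} to
\[
\alpha_i=\sum_{A,e}\sqrt{\Pr(A,e\mid x,S=s_i)}\,\ket A\ket e,\qquad
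\alpha'_j=\sum_{A',e'}\sqrt{\Pr(A',e'\mid x,S'=s'_j)}\,\ket{A'}\ket{e'}.
\]
The noise vectors occupy the reference registers. Inputs are used only as controls, so these superpositions give the same output distributions as the corresponding mixtures. On average, run $11$ is a run on $\cD_1$ conditioned on $\sigma$. Run $01$ is a run on $\cD_0$, because $s_0$ and $s'_1$ are independent.

It remains to bound $\E\Delta_t$. By symmetry, take $t$ odd. Consider the run in which Alice has classical input $A$ and Bob starts in
\[
\sum_{A',e'}\sqrt{\Pr(A',e')}\,\ket{A'}\ket{e'}.
\]
Let $\rho_A$ be Bob's state after message $t$. This state does not depend on $x$, and the leakage assumption lets us apply Lemma~\ref{lem:ext} to it. If Alice starts in $\alpha_i$ instead, Bob's state is $\rho_{x,s_i}$.

For fixed $x$, measuring $S'$ on Bob's input and reference registers commutes with the protocol. The outcome is uniform, and outcome $s'_0$ leaves exactly the run in which Bob started in $\alpha'_0$. Measurement does not increase trace distance, so
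\[
\E_{s'_0}\Delta_t\le\norm{\rho_{x,s_0}-\rho_{x,s_1}}_1.
\]
Lemma~\ref{lem:ext} and the triangle inequality give $\E\Delta_t\le8\cdot2^{-\beta k/4}$. By concavity of the square root, the acceptance probabilities differ by at most $2T\sqrt8\,2^{-\beta k/8}\le6T\,2^{-\beta k/8}$. Averaging over $\sigma$ completes the proof.
\end{proof}

\section{The quantum query and communication lower bounds}\label{sec:final}

There is an absolute constant $\eps_0>0$ for which the following two theorems hold.

\begin{theorem}[Quantum quartic lower bound]\label{thm:query}
Let $0<\eps\le\eps_0$ and $n\ge1/\eps^2$. Every quantum algorithm that estimates the MAX-CUT value of $n$-vertex graphs within $\eps n^2$, with probability at least $2/3$, makes $\Omega(1/\eps^4)$ adjacency queries.
\end{theorem}

\begin{theorem}[Communication and streaming]\label{thm:comm}
Let $0<\eps\le\eps_0$ and $n\ge1/\eps^2$, and put $B=n\log(2\eps^2n)/\eps^2$. Consider estimating the MAX-CUT value of an $n$-vertex graph within a factor $1\pm\eps$.
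\begin{enumerate}[label=(\roman*)]
\item Every quantum protocol, even with prior entanglement, sends $\Omega(B)$ qubits.
\item Every classical or quantum $p$-pass insertion-only streaming algorithm uses space $\Omega(B/p)$.
\item One classical message of $O(B)$ bits suffices, as does one pass with $O(B)$ bits of space.
\end{enumerate}
\end{theorem}

Both lower bounds follow from one consequence of the last two sections.

\begin{lemma}\label{lem:main}
There is an absolute constant $c_2\in(0,1)$ such that the following holds for $d\ge d_0$, $W\ge W_0$ and $N=dW$. For some division of the pairs of $[C_1N]$ between the players, no protocol with at most $N^3$ messages and leakage at most $c_2Nd\log W$ estimates $\MC(G)$ with error less than $c_1N\sqrt d$ on all graphs with at most $C_1Nd$ edges.
\end{lemma}
\begin{proof}
Choose $c_2$ so that $c_2Nd\log W\le\beta km/2$. Suppose that every division has such a protocol. The players construct the graph of Lemma~\ref{lem:graphs}, run the protocol, and accept if the estimate exceeds $\tau_\sigma$. Under each distribution they are correct with probability at least $0.96\cdot2/3=0.64$. Some fixing of the public coins therefore gives acceptance probabilities differing by at least $0.28$. Theorem~\ref{thm:ind} bounds this difference by $6N^32^{-\beta k/8}=o(1)$, a contradiction for large $d_0$.
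\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Take $W=W_0$ and $d=\lfloor a/\eps^2\rfloor$ for a small constant $a>0$. We choose $\eps_0$ afterwards so that $d\ge d_0$. Put $n_0=C_1N=C_1W_0d$, which is at most $n$ for small $a$.

Given a graph $G$ on $n_0$ vertices, form its $L$-fold blow-up with $L=\lfloor n/n_0\rfloor\ge n/(2n_0)$, and pad it to $n$ vertices. A query to this graph costs $O(1)$ queries to $G$. Run the algorithm and divide its output by $L^2$. This estimates $\MC(G)$ with error at most
\[
4\eps n_0^2\le4C_1^2W_0\sqrt a\cdot N\sqrt d<c_1N\sqrt d,
\]
again for small $a$.

Suppose that this takes $q\le\alpha n_0^2$ queries to $G$, where $\alpha<1/2$. By Lemma~\ref{lem:leak}(ii), every division of the pairs has a protocol with $2q+1\le N^3$ messages and leakage at most
\[
h(\alpha)n_0^2=h(\alpha)C_1^2W_0Nd,
\]
where $h$ is the binary entropy function. For a small constant $\alpha$, this contradicts Lemma~\ref{lem:main}. Hence $q=\Omega(n_0^2)=\Omega(1/\eps^4)$.
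\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
(i) Take $d=\lfloor a/\eps^2\rfloor$ and $W=\lfloor n/(C_1d)\rfloor$. For a small constant $a$, and then a small $\eps_0$,
\[
d\ge d_0,\qquad W\ge\max\{W_0,2\eps^2n\},\qquad n/2\le C_1N\le n.
\]
Pad graphs on $C_1N$ vertices with isolated vertices. If a graph has at most $C_1Nd$ edges, relative error $\eps$ gives additive error at most $C_1\sqrt a\,N\sqrt d<c_1N\sqrt d$.

A protocol that sends $q\le\frac12c_2Nd\log W$ qubits has leakage at most $2q$ by Lemma~\ref{lem:leak}(i). After merging turns separated by empty messages, it has at most $q+2\le N^3$ messages. This contradicts Lemma~\ref{lem:main}. Thus $q=\Omega(Nd\log W)=\Omega(B)$.

(ii) Stream Alice's edges before Bob's. The players simulate $p$ passes by handing over the memory $2p-1$ times. Each player keeps the registers needed to purify his or her own operations.

(iii) This is the folklore sampling algorithm; see \cite{LNSW26}. Let $s=\lceil Cn/\eps^2\rceil$ for a large constant $C$. Alice sends her number of edges and a uniform subset of $s$ of them, or all of them if she has fewer. By Hoeffding's inequality and a union bound, with high probability the sample gives the fraction of her edges in every cut to within $\eps/2$. Bob's error is then at most $\eps|E(G)|/2\le\eps\MC(G)$. The message takes
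\[
O(\log n)+\log\sum_{j\le s}\binom{n^2}j=O(B)
\]
bits. Reservoir sampling maintains the same information for the whole graph in one pass.
\end{proof}

\begin{remark}[Why the argument needs small error]
The constant $\eps_0$ is extremely small, and we have not tried to optimize it. The simulation in Section~\ref{sec:sim} adds many edges that contribute almost equally to yes and no instances. The method therefore determines the dependence on $n$ and $\eps$, but it says nothing about approximation ratios close to $1/2$. It also does not decide whether $p$ passes can actually save a factor of order $p$ in space.
\end{remark}

\begin{thebibliography}{BBCMW01}
\small
\bibitem[ACK+16]{ACK16} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~Woodruff, Q.~Zhang. On sketching quadratic forms. ITCS 2016.
\bibitem[AFKK03]{AFKK03} N.~Alon, W.~Fernandez de la Vega, R.~Kannan, M.~Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. Syst. Sci.} 67, 2003.
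\bibitem[ATYY17]{ATYY17} A.~Anshu, D.~Touchette, P.~Yao, N.~Yu. Exponential separation of quantum communication and classical information. STOC 2017.
\bibitem[BBCMW01]{BBCMW01} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, R.~de Wolf. Quantum lower bounds by polynomials. \emph{J. ACM} 48, 2001.
\bibitem[BCW98]{BCW98} H.~Buhrman, R.~Cleve, A.~Wigderson. Quantum vs.\ classical communication and computation. STOC 1998.
\bibitem[BGGLT19]{BGGLT19} V.~Bhattiprolu, M.~Ghosh, V.~Guruswami, E.~Lee, M.~Tulsiani. Approximability of $p\to q$ matrix norms: generalized Krivine rounding and hypercontractive hardness. SODA 2019.
\bibitem[BK26]{BK26} I.~Bender, R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.
\bibitem[BOT02]{BOT02} A.~Bogdanov, K.~Obata, L.~Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.
\bibitem[BW26]{BW26} X.~Bei, W.~Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.
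\bibitem[CGLQ20]{CGLQ20} K.-M.~Chung, S.~Guo, Q.~Liu, L.~Qian. Tight quantum time-space tradeoffs for function inversion. FOCS 2020.
\bibitem[CGS11]{CGS11} L.~Chen, L.~Goldstein, Q.-M.~Shao. \emph{Normal Approximation by Stein's Method}. Springer, 2011.
\bibitem[CKST19]{CKST19} C.~Carlson, A.~Kolla, N.~Srivastava, L.~Trevisan. Optimal lower bounds for sketching graph cuts. SODA 2019.
\bibitem[Din16]{Din16} I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.
\bibitem[DV10]{DV10} A.~De, T.~Vidick. Near-optimal extractors against quantum storage. STOC 2010.
\bibitem[FGGS99]{FGGS99} E.~Farhi, J.~Goldstone, S.~Gutmann, M.~Sipser. Bound on the number of functions that can be distinguished with $k$ quantum queries. \emph{Phys. Rev. A} 60, 1999.
\bibitem[FLM77]{FLM77} T.~Figiel, J.~Lindenstrauss, V.~Milman. The dimension of almost spherical sections of convex bodies. \emph{Acta Math.} 139, 1977.
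\bibitem[FMW25]{FMW25} Y.~Fei, D.~Minzer, S.~Wang. Multi-pass streaming lower bounds for approximating Max-Cut. arXiv:2503.23404, 2025.
\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM} 45, 1998.
\bibitem[GMRS21]{GMRS21} A.~Ghosh, G.~Mishra, R.~Raychaudhury, S.~Sen. A faster algorithm for Max Cut in dense graphs. arXiv:2110.04574, 2021.
\bibitem[GMRS22]{GMRS22} A.~Ghosh, G.~Mishra, R.~Raychaudhury, S.~Sen. Tolerant bipartiteness testing in dense graphs. ICALP 2022.
\bibitem[He26]{He26} S.~He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682, 2026.
\bibitem[JKR19]{JKR19} V.~Jain, F.~Koehler, A.~Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. STOC 2019; arXiv:1808.07226.
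\bibitem[JRS03]{JRS03} R.~Jain, J.~Radhakrishnan, P.~Sen. A lower bound for the bounded round quantum communication complexity of set disjointness. FOCS 2003.
\bibitem[KK15]{KK15} D.~Kogan, R.~Krauthgamer. Sketching cuts in graphs and hypergraphs. ITCS 2015; arXiv:1409.2391.
\bibitem[KK19]{KK19} M.~Kapralov, D.~Krachun. An optimal space lower bound for approximating MAX-CUT. STOC 2019.
\bibitem[KP22]{KP22} J.~Kallaugher, O.~Parekh. The quantum and classical streaming complexity of quantum and classical Max-Cut. FOCS 2022.
\bibitem[Liu23]{Liu23} Q.~Liu. Non-uniformity and quantum advice in the quantum random oracle model. EUROCRYPT 2023.
\bibitem[LNSW26]{LNSW26} Y.~P.~Liu, H.-A.~Nguyen, N.~G.~Singer, D.~Woodruff. Streaming complexity separations for dense and sparse graphs. arXiv:2605.09814, 2026.
\bibitem[MdW16]{MdW16} A.~Montanaro, R.~de Wolf. A survey of quantum property testing. \emph{Theory of Computing Graduate Surveys} 7, 2016.
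\bibitem[MR17]{MR17} P.~Manurangsi, P.~Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. ICALP 2017.
\bibitem[MS08]{MS08} C.~Mathieu, W.~Schudy. Yet another algorithm for dense max cut: go greedy. SODA 2008.
\bibitem[PY91]{PY91} C.~Papadimitriou, M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.} 43, 1991.
\bibitem[RK05]{RK05} R.~Renner, R.~K\"onig. Universally composable privacy amplification against quantum adversaries. TCC 2005.
\bibitem[RV07]{RV07} M.~Rudelson, R.~Vershynin. Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM} 54, 2007.
\bibitem[Sin25]{Sin25} N.~G.~Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714, 2025.
\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
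\bibitem[Wat18]{Wat18} J.~Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press, 2018.
\bibitem[Yar14]{Yar14} G.~Yaroslavtsev. Going for speed: sublinear algorithms for dense $r$-CSPs. arXiv preprint, 2014.
\end{thebibliography}

\end{document}
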